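\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Rad}{Rad}

\title[Confined approximate subgroups and a growth gap]{Confined approximate subgroups and a growth gap in higher rank simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study discrete approximate subgroups of simple Lie groups of real rank at least two, with no assumption on their co-volume. We prove that a confined one is an approximate lattice, commensurable with an arithmetic model set. This establishes for approximate subgroups the conjecture of Margulis that Fr\k{a}czyk and Gelander proved for subgroups. We also show that the growth gap of Leuzinger and Quint holds for every discrete approximate subgroup that is not an approximate lattice.

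Both results are deduced from a form of Meyer's theorem valid in infinite co-volume and in any rank. A discrete approximate subgroup of a simple Lie group is covered by finitely many translates either of a proper algebraic subgroup, or of a set obtained by cutting and projecting a discrete subgroup of a larger semi-simple group.
\end{abstract}

\maketitle

\section{Introduction}

Meyer proved in \cite{Mey} that the discrete and relatively dense approximate subgroups of a Euclidean space all come from lattices in a space of larger dimension. Bj\"orklund and Hartnick \cite{BH} raised the corresponding problem for non-commutative groups. In semi-simple groups it was solved by Hrushovski \cite{Hru} and, for strong approximate lattices in higher rank, by Machado \cite{MacHR}. These theorems assume that the co-volume is finite. The present paper is about conditions that force it to be finite.

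We first fix the vocabulary. An \emph{approximate subgroup} of a group $G$ is a symmetric subset $\Lambda$ that contains $e$ and satisfies $\Lambda^2\subset F\Lambda$ for some finite set $F$. When $G$ is a Lie group, we call $\Lambda$ \emph{discrete} if it is locally finite, that is, if it meets every compact set in a finite set. All powers of $\Lambda$ are then discrete. An \emph{approximate lattice} is a discrete approximate subgroup such that $\Lambda\mathcal F=G$ for some $\mathcal F$ of finite Haar measure. It is \emph{uniform} if $\mathcal F$ can be taken compact. For a discrete subgroup $\Gamma$ of a product $G\times S$ and a compact neighbourhood $D$ of the identity in $S$, put
$$M(\Gamma,D):=p_G\big(\Gamma\cap(G\times D)\big).$$
When $\Gamma$ is a lattice and $D$ is symmetric, this set is called a \emph{model set} and is an approximate lattice \cite{BH,Hru}.

In a simple Lie group of higher rank, a discrete subgroup that is not a lattice is small in two ways: it is not confined, and its growth is exponentially slower than that of a lattice. As far as we know, it was open whether either statement holds for approximate subgroups. There are two difficulties. The group generated by $\Lambda$ may be dense, so that there is no quotient space $\Lambda\backslash G$ to work on. Moreover, $\Lambda$ need not be commensurable with any set $M(\Gamma,D)$, as one sees from the sets on which a quasi-morphism of a discrete free subgroup is small \cite{Hru}. We prove both statements.

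\subsection{Confined approximate subgroups}
We say that a subset $\Xi\subset G$ is \emph{confined} if some compact subset of $G\setminus\{e\}$ meets $g\Xi g^{-1}$ for every $g\in G$. For a discrete subgroup of a centre-free simple Lie group, this means that the injectivity radius of the associated locally symmetric space is bounded above (see \cite[\S1]{BGL}). The following was conjectured by Margulis.

\begin{theorem*}[Fr\k{a}czyk--Gelander, \cite{FG}]
A confined discrete subgroup of a connected centre-free simple Lie group of real rank at least $2$ is a lattice.
\end{theorem*}

This theorem has since been extended to products without property (T) by Bader, Gelander and Levit \cite{BGL}, and made quantitative by Gekhtman, Machado, Solan and Yifrach \cite{GMSY}. These results concern subgroups. Our main result removes that assumption.

\begin{theorem}[Confined approximate subgroups]\label{Theorem: confined}
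Let $G$ be a connected centre-free simple Lie group of real rank at least $2$ and let $\Lambda\subset G$ be a discrete approximate subgroup. The following are equivalent:
\begin{enumerate}
\item $\Lambda^2$ is confined;
\item $\Lambda$ is an approximate lattice;
\item $\Lambda$ is commensurable with a model set $M(\Gamma,D)$, where $S$ is a connected centre-free semi-simple Lie group without compact factors, possibly trivial, and $\Gamma$ is an irreducible lattice in $G\times S$.
\end{enumerate}
In particular, if $\Lambda$ is confined, then it is an approximate lattice.
\end{theorem}

The lattice in (3) is arithmetic by Margulis' theorem. The implication $(2)\Rightarrow(3)$ is due to Hrushovski \cite[Thm 7.4]{Hru}, and our main contribution is $(1)\Rightarrow(3)$. It yields a normal subgroup theorem.

\begin{corollary}[Normal approximate subgroups]\label{Corollary: normal}
Let $G$ be as in Theorem \ref{Theorem: confined} and let $\Lambda\subset G$ be a uniform approximate lattice. Let $\Xi\subset\Lambda$ be an approximate subgroup such that $\bigcup_{\lambda\in\Lambda}\lambda\Xi\lambda^{-1}$ is commensurable with $\Xi$. Then either $\Xi=\{e\}$ or $\Xi$ is commensurable with $\Lambda$.
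\end{corollary}

\subsection{A growth gap}
Write $G=K\exp(\mathfrak a^+)K$ for a Cartan decomposition and $\mu:G\to\mathfrak a^+$ for the Cartan projection. Let $2\rho$ be the sum of the positive restricted roots, counted with multiplicity. Choose a set of positive non-multipliable restricted roots that are pairwise strongly orthogonal (neither the sum nor the difference of two of them is a root), and let $\Theta$ be half their sum. One can arrange that $\Theta>0$ on $\mathfrak a^+\setminus\{0\}$, for instance by choosing the highest root alone.

Leuzinger \cite{Leu} and Quint \cite{Qui} showed that the growth of discrete subgroups of infinite co-volume is bounded away from $2\rho$. Lee and Oh \cite{LO} obtained the explicit bound $2\rho-\Theta$. We prove the same bound for approximate subgroups. For a Patterson--Sullivan theory of approximate groups, see the recent work of Weaver \cite{Wea}.

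\begin{theorem}[Growth gap]\label{Theorem: gap}
Let $G$ be as in Theorem \ref{Theorem: confined} and let $\Lambda\subset G$ be a discrete approximate subgroup that is not an approximate lattice. For every $\epsilon>0$ there is $c>0$ such that for all $v\in\mathfrak a^+$,
$$\big|\{\lambda\in\Lambda:\|\mu(\lambda)-v\|\le1\}\big|\le c\,e^{2\rho(v)-(1-\epsilon)\Theta(v)}.$$
Consequently,
$$\limsup_{t\to\infty}\frac1t\log\big|\{\lambda\in\Lambda:\|\mu(\lambda)\|\le t\}\big|\le\max_{v\in\mathfrak a^+,\ \|v\|=1}(2\rho-\Theta)(v).$$
\end{theorem}

The size of the gap does not depend on the number of translates of $\Lambda$ needed to cover $\Lambda^2$. In $\mathrm{SL}_3(\mathbb R)$, for example, a discrete approximate subgroup whose growth exponent exceeds three quarters of that of a lattice is commensurable with a model set. Both theorems fail in rank one, already for subgroups of $\mathrm{PSL}_2(\mathbb R)$.

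\subsection{Meyer's theorem in infinite co-volume}
The two theorems rest on the following structure result, which holds in any rank.

\begin{proposition}[Semi-simple internal spaces]\label{Proposition: structure}
Let $G$ be a connected centre-free non-compact simple Lie group and let $\Lambda\subset G$ be a discrete approximate subgroup. One of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $\Lambda$ is covered by finitely many cosets of a proper algebraic subgroup;
\item $\Lambda$ is covered by finitely many translates of a set $M(\Gamma,D)$. Here $S$ is a connected centre-free semi-simple Lie group without compact factors, possibly trivial, $D$ is symmetric, and $\Gamma\subset G\times S$ is a discrete subgroup that projects injectively to $G$ and densely to $S$.
\end{enumerate}
Moreover, the data in (ii) can be chosen so that, if $\Gamma$ is a lattice and $G\times S$ has real rank at least $2$, then $\Gamma$ is irreducible and $\Lambda$ is commensurable with $M(\Gamma,D)$.
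\end{proposition}

The proof starts from Hrushovski's quasi-model theorem, as does his treatment of approximate lattices \cite[\S7]{Hru}. The use of bounded cohomology to control the defect of a quasi-model is also his. We remove the radical of the quasi-model by a commutator argument of the kind used by Zassenhaus and Auslander (see \cite[Ch. VIII]{Rag}), which needs no information on co-volume. For related intersection theorems, and for other refinements of quasi-models of discrete approximate subgroups, see \cite[\S4]{MacS} and \cite{MacDef}. Passing to the graph of a model in order to apply a theorem about subgroups is a technique found in \cite[\S3]{MacS}.

Because $\Gamma$ projects densely to $S$, a hypothesis that involves only $G$ has consequences for all of $G\times S$. This lets us apply the results of Fr\k{a}czyk and Gelander for products, and Oh's bounds on matrix coefficients.

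We do not decide whether the group $\Gamma$ in (ii) is a lattice whenever $p_G(\Gamma)$ is not discrete. This is closely related to open questions of Benoist and of Brody, Fisher, Mj and van Limbeek \cite[\S3.1]{BFML}.

\subsection{Outline of the paper}
In \S\ref{Section: background} we state the results on semi-simple groups that we use. Proposition \ref{Proposition: structure} is proved in \S\ref{Section: Meyer}, Theorem \ref{Theorem: confined} and Corollary \ref{Corollary: normal} in \S\ref{Section: confined}, and Theorem \ref{Theorem: gap} in \S\ref{Section: growth}. An appendix contains the general facts about approximate subgroups and quasi-models that we need.

\subsection{Notation}
Two subsets $\Xi_1,\Xi_2$ of a group are \emph{commensurable} if each is covered by finitely many left translates, and by finitely many right translates, of the other. We write $[x,y]=xyx^{-1}y^{-1}$. The projection from a product to a factor $N$ is denoted by $p_N$. From now on, $G$ is a connected centre-free non-compact simple Lie group with Lie algebra $\mathfrak g$.

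\section{Semi-simple Lie groups and their lattices}\label{Section: background}

\subsection{Algebraic subgroups}\label{Subsection: algebraic}
We identify $G$ with the identity component of $\Aut(\mathfrak g)$. An \emph{algebraic subgroup} of $G$ is the intersection with $G$ of a real algebraic subgroup of $\Aut(\mathfrak g)$. These subgroups satisfy the descending chain condition. A subgroup is \emph{Zariski-dense} if it lies in no proper algebraic subgroup. It then acts irreducibly on $\mathfrak g$.

An algebraic subgroup $R$ is either reductive or contained in a proper parabolic subgroup \cite{BT}. If it is reductive, then it is stable under a Cartan involution $\theta$ \cite{Mos}. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the associated decomposition, $o$ for the associated point of the symmetric space $X$ of $G$, and $\mathfrak p_R=\mathfrak p\cap\operatorname{Lie}(R)$. The orbit $Ro=\exp(\mathfrak p_R)o$ is then a closed totally geodesic submanifold of $X$.

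\subsection{Rigidity of higher rank lattices}
Let a group $\Gamma$ act orthogonally on a finite dimensional Euclidean space $V$. A \emph{quasi-cocycle} is a map $b:\Gamma\to V$ such that $b(xy)-b(x)-x\cdot b(y)$ is bounded on $\Gamma\times\Gamma$. When the action is trivial we speak of a \emph{quasi-morphism}.

\begin{theorem}[Margulis; Burger--Monod]\label{Theorem: rigidity}
Let $\Gamma$ be an irreducible lattice in a connected centre-free semi-simple Lie group without compact factors and of real rank at least $2$. Then:
\begin{enumerate}
\item $\Gamma$ has finite abelianisation, and the Zariski-closure of its image in any finite dimensional real representation has semi-simple Lie algebra;
\item every quasi-cocycle of $\Gamma$ with values in a finite dimensional orthogonal representation is bounded.
\end{enumerate}
\end{theorem}

For (1) see \cite[Ch. IX, \S\S5--6]{Mar}. Part (2) follows from the vanishing of $H^1(\Gamma;V)$, which is a consequence of (1), and from the injectivity of $H^2_b(\Gamma;V)\to H^2(\Gamma;V)$ \cite{BM1,BM2}. It is also a special case of \cite[Thm 1.3]{MacStr}.

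\subsection{Conjugate limits and matrix coefficients}
A \emph{conjugate limit} of a closed subset of a Lie group is a limit of its conjugates in the Chabauty topology. If every conjugate of the subset meets a given compact set, then so does every conjugate limit.

\begin{theorem}[Fr\k{a}czyk--Gelander, \S1.5 and \S9 of \cite{FG}]\label{Theorem: FG}
Let $L$ be a connected centre-free semi-simple Lie group without compact factors and let $\Gamma\subset L$ be a discrete subgroup. Suppose that there is no non-trivial product $N$ of simple factors of $L$ such that $\Gamma\cap N$ is a lattice in $N$. Then some conjugate limit of $\Gamma$ is contained in the product of the rank one factors of $L$.
\end{theorem}

They prove more: every stationary limit of the random conjugates of $\Gamma$ is supported on such subgroups. Note that $L$ is not required to have property (T).

\begin{theorem}[Oh, Thms 1.1 and 1.2 of \cite{Oh}]\label{Theorem: Oh}
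Suppose that $G$ has real rank at least $2$. For every $\epsilon>0$ there is $c_\epsilon$ with the following property. If $\pi$ is a unitary representation of $G$ without non-zero invariant vectors and $\Phi$ is a $K$-invariant vector, then
$$|\langle\pi(g)\Phi,\Phi\rangle|\le c_\epsilon\, e^{-(1-\epsilon)\Theta(\mu(g))}\|\Phi\|^2\quad\text{for all }g\in G.$$
\end{theorem}

\subsection{Quasi-morphisms of reductive groups}
Every class in the second continuous real cohomology of a connected semi-simple Lie group with finite centre has a bounded continuous representative (\cite{GW}, see also \cite{BM1}). We use this in the following well-known form.

\begin{lemma}\label{Lemma: quasi-morphism}
Let $L$ be a connected Lie group with centre $Z$ such that $L/Z$ is semi-simple and centre-free. There is a continuous quasi-morphism $q:L\to\mathbb R^m$ such that $g\mapsto(q(g),gZ)$ is a proper map from $L$ to $\mathbb R^m\times L/Z$.
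\end{lemma}

\begin{proof}
Let $K'\subset L$ be the inverse image of a maximal compact subgroup of $L/Z$. The space $K'\backslash L$ is contractible. So $K'$ is connected and $L\to K'\backslash L$ has a continuous section $\sigma$. Since $K'/Z$ is compact, $K'$ is the direct product of a compact group and a group $\mathbb R^m$. Let $q_0(g)$ be the $\mathbb R^m$-component of $g\sigma(K'g)^{-1}\in K'$, where we normalise $\sigma(K')=e$.

The restriction of $q_0$ to $Z$ is a proper homomorphism, and $q_0(zg)=q_0(z)+q_0(g)$ for $z\in Z$. Hence $g\mapsto(q_0(g),gZ)$ is proper, and $q_0(gh)-q_0(g)-q_0(h)$ descends to a continuous $2$-cocycle on $L/Z$. By the fact recalled above, adding a suitable continuous function of $gZ$ to $q_0$ makes this cocycle bounded. This does not affect properness.
\end{proof}

\section{An extension of Meyer's theorem to infinite co-volume}\label{Section: Meyer}

\subsection{Lie quasi-models}\label{Subsection: chain}

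\begin{definition}\label{Definition: quasi-model}
A \emph{Lie quasi-model} of an approximate subgroup $\Lambda$ is a map $f:\Gamma\to H$ from a subgroup $\Gamma\subset\langle\Lambda\rangle$ to a connected Lie group, together with a closed normal subgroup $A\simeq\mathbb R^n$ of $H$ that carries an $H$-invariant inner product, such that:
\begin{enumerate}
\item there is a closed ball $E\subset A$ about the identity with $f(xy)\in Ef(x)f(y)$ for all $x,y\in\Gamma$;
\item the induced homomorphism $\Gamma\to H/A$ has dense image;
\item $f^{-1}(D)$ is commensurable with $\Lambda$ for every sufficiently large compact set $D\subset H$.
\end{enumerate}
\end{definition}

Every approximate subgroup has a Lie quasi-model (Corollary \ref{Corollary: Lie quasi-model}). The ball $E$ is symmetric and invariant under conjugation. So (1) gives $f(e)\in E$, $f(x^{-1})\in E^2f(x)^{-1}$ and
\begin{equation}\label{Equation: commutator}
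f([x,y])\in E^7\,[f(x),f(y)].
\end{equation}

For the rest of this section we fix a discrete approximate subgroup $\Lambda\subset G$ and a Lie quasi-model $f:\Gamma\to H$ of it. Let $S$ be obtained from $H/\Rad(H)$ by dividing out first the centre and then the compact factors. Using the closed derived series of $\Rad(H)/A$, we find closed normal subgroups
$$\{e\}=N_0\subset N_1=A\subset N_2\subset\dots\subset N_r,\qquad H/N_r=S,$$
such that each $N_{i+1}/N_i$ is connected abelian, central in $H/N_i$, or compact. Let $f_i:\Gamma\to H/N_i$ be the map induced by $f$. It is a homomorphism with dense image when $i\ge1$. We write $\phi=f_r:\Gamma\to S$.

\subsection{Removing the radical}
We now show that the graph of $\phi$ is discrete when $\Gamma$ is Zariski-dense. The first step is a bound on iterated commutators of elements that are small only modulo an abelian normal subgroup.

\begin{lemma}\label{Lemma: trap}
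Let $L$ be a Lie group and let $V$ be a closed normal subgroup that is connected abelian or central. There is a neighbourhood $W$ of the identity in $L$ with the following property. For every finite set $T\subset VW$ and every compact set $E'\subset V$, there is a compact set $D\supset T$ such that $E'[x,y]\subset D$ for all $x,y\in D$.
\end{lemma}

\begin{proof}
Let $W$ be the image under $\exp$ of a closed ball that is small enough for $W$ to be stable under taking commutators. If $V$ is central, choose a compact set $V_0\subset V$ with $E'\subset V_0$ and $T\subset V_0W$. Commutators of elements of $V_0W$ lie in $W$, so $D=V_0W$ works.

Suppose that $V$ is connected abelian and fix a norm on its Lie algebra $\mathfrak v$. For $Y,Z\in\mathfrak v$ and $g,h\in W$ we have
$$[e^Yg,e^Zh]=\exp\Big(\big(1-\Ad(ghg^{-1})\big)Y+\big(\Ad(g)-\Ad([g,h])\big)Z\Big)\,[g,h].$$
Shrink $W$ so that the two operators in this formula have norm at most $1/4$ on $\mathfrak v$. Let $\mathfrak v_t$ be the closed ball of radius $t$. Since $\exp:\mathfrak v\to V$ is open and onto, for large $t$ we have $T\subset\exp(\mathfrak v_t)W$ and $E'\subset\exp(\mathfrak v_{t/2})$. Then $D=\exp(\mathfrak v_t)W$ works.
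\end{proof}

\begin{proposition}\label{Proposition: discrete}
If $\Gamma$ is Zariski-dense in $G$, then $\phi^{-1}(D)$ is locally finite in $G$ for every compact set $D\subset S$.
\end{proposition}

\begin{proof}
We show by induction on $i$ that inverse images of compact sets under $f_i$ are locally finite. For $i=0$ this follows from Definition \ref{Definition: quasi-model}(3). Suppose that it holds for $i$ and fails for $i+1$. Then $V=N_{i+1}/N_i$ is not compact, so Lemma \ref{Lemma: trap} applies to $V\subset H/N_i$. Let $W$ be the neighbourhood it provides.

There are pairwise distinct elements $\gamma_n\in\Gamma$ such that both $\gamma_n$ and $f_{i+1}(\gamma_n)$ converge. Put $u_n=\gamma_n^{-1}\gamma_{n+1}$. Then $u_n\ne e$, $u_n\to e$ and $f_{i+1}(u_n)\to e$. Write $u_n=\exp(Y_n)$ with $Y_n\to0$. After passing to a subsequence, $Y_n/\|Y_n\|$ converges to some $Y\neq0$. As $\Gamma$ acts irreducibly on $\mathfrak g$, there are $x_1,\dots,x_d\in\Gamma$ such that the vectors $\Ad(x_j)Y$ form a basis of $\mathfrak g$. Fix $n$ so large that the elements $v_j=x_ju_nx_j^{-1}$ have the following properties:
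\begin{enumerate}[label=(\alph*)]
\item $\|v_j-1\|\le1/16$ for the operator norm on $\operatorname{End}(\mathfrak g)$, and the power series for $\log v_j$ converges to $\ad(\Ad(x_j)Y_n)$;
\item the vectors $\Ad(x_j)Y_n$ form a basis of $\mathfrak g$;
\item $f_i(v_j)\in VW$.
\end{enumerate}
By (a), an element of $G$ that commutes with $v_j$ fixes $\Ad(x_j)Y_n$. By (b), only the identity commutes with every $v_j$. We can therefore define non-trivial elements $c_k\in\Gamma$ by $c_0=v_1$ and $c_{k+1}=[v_{j_k},c_k]$, where $v_{j_k}$ is chosen not to commute with $c_k$.

For matrices $v,c$ within $1/2$ of the identity we have $\|[v,c]-1\|\le8\|v-1\|\,\|c-1\|$. So $c_k\to e$ by (a). On the other hand, (c) allows us to apply Lemma \ref{Lemma: trap} to $T=\{f_i(v_1),\dots,f_i(v_d)\}$, with $E'=E^7$ if $i=0$ and $E'=\{e\}$ otherwise. Let $D$ be the resulting compact set. By \eqref{Equation: commutator} and induction on $k$, we have $f_i(c_k)\in D$ for all $k$. Hence $f_i^{-1}(D)$ accumulates at $e$, a contradiction.
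\end{proof}

\subsection{The case of a lattice}
In general $\phi^{-1}(D)$ can be much larger than $\Lambda$. This does not happen for higher rank lattices.

\begin{proposition}\label{Proposition: lattice}
Suppose that $\Gamma$ is isomorphic to a lattice as in Theorem \ref{Theorem: rigidity}. Then $f(\phi^{-1}(D))$ is relatively compact in $H$ for every compact set $D\subset S$.
\end{proposition}

\begin{proof}
We first determine the structure of $H$, and then bound $f$ by means of a quasi-morphism and a quasi-cocycle.

Write $L=H/A$, with Lie algebra $\mathfrak l$ and centre $Z_L$. The image of $\Gamma$ is dense in $L$. By Theorem \ref{Theorem: rigidity}(1), the Zariski-closure of $\Ad(L)$ has semi-simple Lie algebra. This Lie algebra contains $\ad(\mathfrak l)$ as an ideal, so $\ad(\mathfrak l)$ is semi-simple. Hence $\mathfrak l$ is reductive, $L/Z_L$ is semi-simple and centre-free, and $S$ is the quotient of $L/Z_L$ by its compact factors. Since $\Gamma$ has finite abelianisation, the commutator subgroup of $L$ is dense in $L$.

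Write $A=A_0\oplus A_1$, where $A_0$ is the space of $H$-fixed vectors and $A_1$ is its orthogonal complement. Put $H'=H/A_1$. This is a central extension of $L$ by $A_0$. Let $z\in H'$ project into $Z_L$. Then $h\mapsto[h,z]$ is a continuous homomorphism from $H'$ to $A_0$ that factors through $L$, so it is trivial. Thus the centre $Z'$ of $H'$ is the inverse image of $Z_L$, and $H'/Z'=L/Z_L$.

Let $f':\Gamma\to H'$ be induced by $f$, and let $q:H'\to\mathbb R^m$ be given by Lemma \ref{Lemma: quasi-morphism}. By Definition \ref{Definition: quasi-model}(1), $q\circ f'$ is a quasi-morphism of $\Gamma$. It is bounded by Theorem \ref{Theorem: rigidity}(2). The map $H'/Z'\to S$ has compact kernel, so the properness in Lemma \ref{Lemma: quasi-morphism} shows that
\begin{equation}\label{Equation: bounded}
f'(\phi^{-1}(D))\text{ is relatively compact in }H'.
\end{equation}

We next show that $H\to H'$ splits. Let $\mathfrak h=\mathfrak s\ltimes\mathfrak r$ be a Levi decomposition of the Lie algebra of $H$, and let $H_{\mathfrak s}$ be the normaliser of $\mathfrak s$ in $H$. Since the Lie algebra of $H'$ is reductive, $[\mathfrak h,\mathfrak r]\subset\operatorname{Lie}(A_1)$. By Malcev's theorem all Levi subalgebras are therefore conjugate under $A_1$. Hence $H=A_1H_{\mathfrak s}$.

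Suppose that $Y\in\operatorname{Lie}(A_1)$ and that $e^Y$ normalises $\mathfrak s$. For $Z\in\mathfrak s$ we have $\Ad(e^Y)Z=Z+[Y,Z]$, so $[Y,\mathfrak s]=0$. The analytic subgroup of $L$ associated with $\mathfrak s$ is the commutator subgroup of $L$, which is dense. So $Y$ is fixed by $H$, and $Y=0$ by the definition of $A_1$. We conclude that $H=A_1\rtimes H_{\mathfrak s}$.

Define $b:H\to A_1$ by $b(ah)=a$ for $a\in A_1$ and $h\in H_{\mathfrak s}$. This is a continuous cocycle for the orthogonal action of $H$ on $A_1$, and $A$ acts trivially. So $b\circ f$ is a quasi-cocycle of $\Gamma$, and it is bounded by Theorem \ref{Theorem: rigidity}(2). The map $H\to A_1\times H'$ given by $b$ and the projection is a homeomorphism. Together with \eqref{Equation: bounded}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Proposition: structure}]
By Definition \ref{Definition: quasi-model}(3), $\Lambda$ is covered by finitely many translates of $\phi^{-1}(D)\subset\Gamma$ for some symmetric compact neighbourhood $D$ of the identity in $S$. If $\Gamma$ is not Zariski-dense, then (i) holds. Otherwise, identify $\Gamma$ with the graph of $\phi$ in $G\times S$. It is discrete by Proposition \ref{Proposition: discrete}, and $\phi^{-1}(D)=M(\Gamma,D)$. So (ii) holds.

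Suppose that $\Gamma$ is a lattice and that $G\times S$ has rank at least $2$. A finite index subgroup of $\Gamma$ is a product of irreducible lattices in normal subgroups of $G\times S$ \cite[Thm 5.22]{Rag}. If there were more than one, one of them would lie in $S$, contrary to the injectivity of $p_G$ on $\Gamma$. So $\Gamma$ is irreducible. By Proposition \ref{Proposition: lattice}, $M(\Gamma,D)\subset f^{-1}(D')$ for some compact set $D'\subset H$. Hence $M(\Gamma,D)$ is commensurable with $\Lambda$.
\end{proof}

\section{Confined approximate subgroups}\label{Section: confined}

\subsection{Elementary considerations}
The lemmas of this subsection hold in any rank. The first two describe how confinement behaves under commensurability.

\begin{lemma}\label{Lemma: finite}
A finite subset of $G$ is not confined.
\end{lemma}

\begin{proof}
Let $F\subset G\setminus\{e\}$ be finite. Each $G$-orbit in the visual boundary of $X$ is a connected analytic manifold on which $G$ acts faithfully. So there is a boundary point that is fixed by no element of $F$. Let $c$ be a geodesic ray that tends to this point. For $x\in F$, the convex function $t\mapsto d(c(t),xc(t))$ is unbounded, hence tends to infinity. Choose $g_n$ with $g_nc(n)=c(0)$. Then $g_nxg_n^{-1}\to\infty$ for all $x\in F$.
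\end{proof}

\begin{lemma}\label{Lemma: commensurable}
Let $\Xi_1\subset G$ be closed and confined. If $\Xi_1\subset F\Xi_2$ with $F$ finite, then $\Xi_2^{-1}\Xi_2$ is confined.
\end{lemma}

\begin{proof}
Otherwise there are $g_n\in G$ such that $g_n\Xi_2^{-1}\Xi_2g_n^{-1}$ eventually avoids each compact subset of $G\setminus\{e\}$. We may assume that $g_n\Xi_1g_n^{-1}$ converges in the Chabauty topology. The limit is confined, hence infinite by Lemma \ref{Lemma: finite}. So there are elements $x_{j,n}\in\Xi_1$, for $0\le j\le|F|$, such that the sequences $g_nx_{j,n}g_n^{-1}$ have pairwise distinct limits.

For some $j\ne k$ and infinitely many $n$, the elements $x_{j,n}$ and $x_{k,n}$ lie in the same one of the $|F|$ translates of $\Xi_2$. Then $x_{j,n}^{-1}x_{k,n}\in\Xi_2^{-1}\Xi_2$, and the conjugates of these elements by $g_n$ converge to a non-trivial element. This is a contradiction.
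\end{proof}

A proper algebraic subgroup of positive dimension is confined. Its locally finite subsets are not.

\begin{lemma}\label{Lemma: density}
A locally finite subset $\Xi$ of a proper algebraic subgroup of $G$ is not confined.
\end{lemma}

\begin{proof}
Suppose that every conjugate of $\Xi$ meets the compact set $C\subset G\setminus\{e\}$.

Assume first that $\Xi$ lies in a proper parabolic subgroup $Q$, with Levi decomposition $Q=L\ltimes U$. We claim that $\Xi\cap L$ is confined. Choose $a$ in the centre of $L$ such that $a^{-n}ua^n\to e$ uniformly on compact subsets of $U$. Let $g\in G$. For each $n$ there is $x_n\in\Xi$ such that $a^nx_na^{-n}$ lies in the compact set $g^{-1}Cg\cap Q$. The $L$-components of the $x_n$ are thus bounded, and their $U$-components tend to $e$. Since $\Xi$ is locally finite, the $x_n$ take finitely many values. So $x_n\in L$ for large $n$, and then $gx_ng^{-1}\in C$. This proves the claim.

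By \S\ref{Subsection: algebraic}, in all cases there are a Cartan involution $\theta$ and a proper $\theta$-stable algebraic subgroup $R$ such that $\Xi\cap R$ is confined. Choose $R$ minimal among such $\theta$-stable subgroups, and let $C$ now be a compact subset of $G\setminus\{e\}$ that meets every conjugate of $\Xi\cap R$. Let $\mathfrak p'$ be the orthogonal complement of $\mathfrak p_R$ in $\mathfrak p$. We show that $R$ fixes every $Y\in\mathfrak p'$.

Put $a_t=\exp(tY)$, and $\delta_x(t)=d(a_to,xa_to)$ for $x\in R$. The nearest point projection from $X$ to $Ro$ is $R$-equivariant and $1$-Lipschitz, and it sends $a_to$ to $o$. So the convex function $\delta_x$ attains its minimum at $0$. Let $g\in G$ and choose $x_n\in\Xi\cap R$ with $ga_{-n}x_na_ng^{-1}\in C$. Then $\delta_{x_n}(n)$ is bounded, hence so is $\delta_{x_n}(0)$. By local finiteness, $x_n$ equals a fixed element $x$ for infinitely many $n$.

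On $[0,\infty)$, the function $\delta_x$ is now convex, non-decreasing and bounded, so it is constant there. As $\delta_x^2$ is real analytic, it is constant on $\mathbb R$. Thus $a_{-t}xa_t$ is bounded for $t\in\mathbb R$. Since $\ad Y$ is diagonalisable over $\mathbb R$, this forces $x$ to commute with every $a_t$. So $x$ lies in the stabiliser $R_Y$ of $Y$ in $R$, and $gxg^{-1}\in C$. We have shown that $\Xi\cap R_Y$ is confined. The group $R_Y$ is algebraic and $\theta$-stable, so $R_Y=R$ by minimality.

In particular $[\mathfrak p_R,\mathfrak p']=0$. The subalgebra $\mathfrak p_R+[\mathfrak p_R,\mathfrak p_R]$ is therefore normalised by $\mathfrak p$, which generates $\mathfrak g$. It is an ideal contained in $\operatorname{Lie}(R)\neq\mathfrak g$, so it is zero. Hence $\mathfrak p'=\mathfrak p$ and $R$ acts trivially on $\mathfrak g$. This gives $R=\{e\}$, which is absurd.
\end{proof}

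\subsection{Model sets are confined}

\begin{proposition}\label{Proposition: converse}
A model set $M(\Gamma,D)$ as in Theorem \ref{Theorem: confined}(3) is confined.
\end{proposition}

\begin{proof}
Suppose that $g_nM(\Gamma,D)g_n^{-1}$ eventually avoids each compact subset of $G\setminus\{e\}$. After passing to a subsequence, the points $(g_n,e)\Gamma$ either converge or tend to infinity in $(G\times S)/\Gamma$.

Suppose that they converge to $(g,s)\Gamma$. The projection of $\Gamma$ to $S$ is dense and its projection to $G$ is injective. So $(g,s)\Gamma(g,s)^{-1}$ meets the open set $(G\setminus\{e\})\times\operatorname{int}(D)$. A point of this intersection is a limit of elements of the groups $(g_n,e)\Gamma(g_n,e)^{-1}$, which is a contradiction.

In the other case $\Gamma$ is not uniform. By Margulis' arithmeticity theorem \cite[Ch. IX]{Mar}, there are a number field $k$ and an adjoint absolutely simple $k$-group $\mathbf G$ with the following properties. The group $G\times S$ is the identity component of $\prod_{w\mid\infty}\mathbf G(k_w)$, with $G$ corresponding to a place $v$. The group $\Gamma$ is commensurable with the stabiliser of an $\mathcal O_k$-lattice $\mathfrak L\subset\operatorname{Lie}(\mathbf G)(k)$, which we may take to be stable under the bracket. In particular, there is an integer $m\ge1$ such that $\exp(mY)\in\Gamma$ for every nilpotent $Y\in\mathfrak L$.

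Mahler's criterion provides non-zero $Y_n\in\mathfrak L$ with $\Ad(g_n,e)Y_n\to0$. The characteristic polynomial of $\ad Y_n$ on the $\mathbb Z$-module $\mathfrak L$ has integer coefficients, so $Y_n$ is nilpotent for large $n$. Let $Z_n\ne0$ be the $\mathfrak g$-component of $\Ad(g_n,e)Y_n$. The set
$$\{a\in\mathcal O_k:|a|_w\le1\text{ for all infinite places }w\ne v\}$$
is relatively dense in $k_v$ (\cite{Mey}, see \cite[\S2.2]{MacS}). Since $Z_n\to0$, we can choose $a_n$ in this set with $\|ma_nZ_n\|\to1$. Put $\gamma_n=\exp(ma_nY_n)\in\Gamma$. Then $p_S(\gamma_n)\to e$, so $p_G(\gamma_n)\in M(\Gamma,D)$ for large $n$. But $g_np_G(\gamma_n)g_n^{-1}=\exp(ma_nZ_n)$ has a subsequence that converges to a non-trivial unipotent element. This is again a contradiction.
\end{proof}

\subsection{From confinement to finite co-volume}

\begin{proof}[Proof of Theorem \ref{Theorem: confined}]
The equivalence of (2) and (3) is known, as recalled in the introduction. The implication $(3)\Rightarrow(1)$ follows from Proposition \ref{Proposition: converse} and Lemma \ref{Lemma: commensurable}.

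Assume (1) and apply Proposition \ref{Proposition: structure}. In case (i), $\Lambda$ is covered by finitely many translates of $\Lambda^2\cap R$ for a proper algebraic subgroup $R$ (Lemma \ref{Lemma: cosets}). Then $\Lambda^4\cap R$ is confined by Lemma \ref{Lemma: commensurable}, contrary to Lemma \ref{Lemma: density}. So we are in case (ii). By Lemma \ref{Lemma: commensurable}, some compact set $C\subset G\setminus\{e\}$ meets every $G$-conjugate of $M(\Gamma,D^2)$.

We claim that every conjugate of $\Gamma$ in $G\times S$ meets $C\times D^4$. Let $(g,s)\in G\times S$. As $p_S(\Gamma)$ is dense, we can write $(g,s)=(g',s')\gamma$ with $\gamma\in\Gamma$ and $s'\in D$. Then
$$(g,s)\Gamma(g,s)^{-1}=(g',s')\Gamma(g',s')^{-1}.$$
There is $(x,y)\in\Gamma$ with $y\in D^2$ and $g'xg'^{-1}\in C$. Its conjugate by $(g',s')$ lies in $C\times D^4$, which proves the claim.

Every conjugate limit of $\Gamma$ therefore projects non-trivially to $G$, which has rank at least $2$. By Theorem \ref{Theorem: FG}, $\Gamma\cap N$ is a lattice in some non-trivial product $N$ of simple factors of $G\times S$. Since $\Gamma\cap S$ is trivial, we have $N=G\times S_1$ for a decomposition $S=S_1\times S_2$.

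The group $p_N(\Gamma)$ normalises the lattice $\Gamma\cap N$, and hence contains it with finite index \cite[Cor. 5.17]{Rag}. The projection $p_N$ is injective on $\Gamma$, so $\Gamma\cap N$ has finite index in $\Gamma$. Thus $p_{S_2}(\Gamma)$ is finite. It is also dense, so $S_2$ is trivial and $\Gamma$ is a lattice in $G\times S$. The last assertion of Proposition \ref{Proposition: structure} now gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary: normal}]
Suppose that $\Xi$ contains an element $\xi\ne e$, and put $\Xi'=\bigcup_{\lambda\in\Lambda}\lambda\Xi\lambda^{-1}\subset\Lambda^3$. Write $G=B\Lambda$ with $B$ compact. If $g=b\lambda$ with $b\in B$ and $\lambda\in\Lambda$, then $g\Xi'g^{-1}$ contains $b\xi b^{-1}$. So $\Xi'$ is confined, and hence so is $\Xi^2$ by Lemma \ref{Lemma: commensurable}. By Theorem \ref{Theorem: confined}, $\Xi$ is an approximate lattice. Two approximate lattices one of which contains the other are commensurable \cite[Lem. A.4]{Hru}.
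\end{proof}

\section{The growth of discrete approximate subgroups}\label{Section: growth}

\subsection{Counting with matrix coefficients}
For $v\in\mathfrak a^+$ and $r>0$, put $B(v,r)=\{g\in G:\|\mu(g)-v\|\le r\}$. We use two standard facts. First,
\begin{equation}\label{Equation: Cartan}
\|\mu(gxh)-\mu(x)\|\le\|\mu(g)\|+\|\mu(h)\|\quad\text{for all }g,x,h\in G.
\end{equation}
Second, the Haar measure of $B(v,r)$ is at most $c_re^{2\rho(v)}$, with $c_r$ independent of $v$.

The next lemma adapts the counting argument used for subgroups in \cite{Qui,LO}. We allow the subgroup $R$ to be non-unimodular so that both cases of Proposition \ref{Proposition: structure} can be treated together.

\begin{lemma}\label{Lemma: counting}
Let $S$ be a unimodular Lie group, let $R$ be a closed subgroup of $L=G\times S$, and let $\pi$ be the quasi-regular representation of $L$ on $L^2(L/R)$. Let $\Xi\subset R$ be a symmetric set such that $e$ is isolated in $\Xi^2$ and $p_S(\Xi)$ is relatively compact. For every $r>0$ there are $s>0$ and a $K$-invariant vector $\Phi$ such that for all $v\in\mathfrak a^+$,
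$$\big|\{\xi\in\Xi:p_G(\xi)\in B(v,r)\}\big|\le\int_{B(v,s)}\langle\pi(g)\Phi,\Phi\rangle\,dg.$$
\end{lemma}

\begin{proof}
Let $dy$ be a left Haar measure on $R$ and let $\Delta$ be the modular function, normalised so that $dm(y)=\Delta(y)^{-1/2}dy$ is invariant under inversion. Integration along cosets against $m$ gives an $L$-equivariant map $\psi\mapsto\Phi_\psi$ from $C_c(L)$ to the space of $\pi$. For real $\psi$ it satisfies
\begin{equation}\label{Equation: coefficient}
\langle\pi(g)\Phi_\psi,\Phi_\psi\rangle=\int_R\int_L\psi(g^{-1}xy)\psi(x)\,dx\,dm(y),
\end{equation}
see \cite[Ch. 6]{Fol}.

Choose a compact neighbourhood $O$ of the identity in $R$ such that the sets $\xi O$, for $\xi\in\Xi$, are pairwise disjoint. Let $D_1$ be a compact neighbourhood of the identity in $S$, and put $B_1=B(0,1)$. Choose a non-negative left $K$-invariant function $\psi\in C_c(L)$ that is at least $1$ on $B_1\times D_1$ and on $B_1\times D_1p_S(\Xi O)$. Finally, put $s=r+2+\max_{y\in O}\|\mu(p_G(y))\|$.

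Let $\xi\in\Xi$ satisfy $p_G(\xi)\in B(v,r)$, and let $y\in\xi O$. If $x\in B_1\times D_1$ and $g\in p_G(xy)B_1$, then $\psi(g^{-1}xy)\psi(x)\ge1$, and $g\in B(v,s)$ by \eqref{Equation: Cartan}. Hence
$$\int_{B(v,s)}\int_L\psi(g^{-1}xy)\psi(x)\,dx\,dg\ge\kappa,$$
where $\kappa>0$ is the product of the measures of $B_1$ and $B_1\times D_1$. If in addition $\Delta(\xi)\le1$, then $m(\xi O)\ge m(O)$. By \eqref{Equation: coefficient}, the number of these $\xi$ is therefore at most
$$\frac1{\kappa\, m(O)}\int_{B(v,s)}\langle\pi(g)\Phi_\psi,\Phi_\psi\rangle\,dg.$$
To count the elements with $\Delta(\xi)>1$, apply the same argument to their inverses, which lie in $\Xi$. This gives the same bound with $B(v,s)^{-1}$ in place of $B(v,s)$. The two integrals are equal, because $G$ is unimodular and the matrix coefficient is real. A multiple of $\Phi_\psi$ has the required property.
\end{proof}

\subsection{The gap}

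\begin{proof}[Proof of Theorem \ref{Theorem: gap}]
Apply Proposition \ref{Proposition: structure}. In each case we find $S$, $R$ and $\Xi$ as in Lemma \ref{Lemma: counting} such that $\Lambda\subset Fp_G(\Xi)$ with $F$ finite and $\pi$ has no non-zero $G$-invariant vector.

In case (i), take $S$ trivial, $R$ the proper algebraic subgroup and $\Xi=\Lambda^2\cap R$ (Lemma \ref{Lemma: cosets}). A non-zero invariant vector would give a finite invariant measure on $G/R$. This is excluded by the Borel density theorem.

In case (ii), take $R=\Gamma$ and $\Xi=\Gamma\cap(G\times D)$. A $G$-invariant vector lifts to a locally square integrable function on $S$ that is invariant under right translation by the dense subgroup $p_S(\Gamma)$. So it is constant. If it were non-zero, $\Gamma$ would be a lattice. By the last assertion of Proposition \ref{Proposition: structure}, $\Lambda$ would then be an approximate lattice, contrary to our assumption.

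Put $r=1+\max_{x\in F}\|\mu(x)\|$. By \eqref{Equation: Cartan} and Lemma \ref{Lemma: counting},
$$|\Lambda\cap B(v,1)|\le|F|\int_{B(v,s)}\langle\pi(g)\Phi,\Phi\rangle\,dg.$$
Theorem \ref{Theorem: Oh} and the bound on the measure of $B(v,s)$ give the first inequality of the theorem. The second follows, because the part of $\mathfrak a^+$ of norm at most $t$ is covered by a number of unit balls that is polynomial in $t$.
\end{proof}

\appendix
\section{Approximate subgroups}

\subsection{Intersections with subgroups}

\begin{lemma}\label{Lemma: cosets}
If an approximate subgroup $\Lambda$ is covered by finitely many cosets of a subgroup $R$, then it is covered by finitely many translates of $\Lambda^2\cap R$.
\end{lemma}

\begin{proof}
By symmetry we may use left cosets. For $\lambda\in\Lambda$ we have $\Lambda\cap\lambda R\subset\lambda(\Lambda^2\cap R)$. Choose one such $\lambda$ in each coset that meets $\Lambda$.
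\end{proof}

\subsection{Quasi-models}
The following theorem is proved in \cite[Thm 4.2 and \S5]{Hru}. Our formulation is taken from \cite[Thm 2.9]{MacStr}. Another construction of quasi-models is given by Krupi\'nski and Pillay \cite{KP}.

\begin{theorem}[Hrushovski]\label{Theorem: Hrushovski}
Let $\Lambda$ be an approximate subgroup. There are a finite index subgroup $\Gamma_0\subset\langle\Lambda\rangle$, a locally compact group $H_0$, a closed normal subgroup $A\simeq\mathbb R^n$ of $H_0$ with an $H_0$-invariant inner product, and a map $f:\Gamma_0\to H_0$ such that:
\begin{enumerate}
\item the elements $f(xy)f(y)^{-1}f(x)^{-1}$ lie in a fixed ball of $A$;
\item $f^{-1}(D)$ is commensurable with $\Lambda$ for every sufficiently large compact set $D\subset H_0$.
\end{enumerate}
\end{theorem}

The passage to Lie groups is also carried out in \cite[\S5]{Hru}. We give the short argument for the exact statement we use.

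\begin{corollary}\label{Corollary: Lie quasi-model}
Every approximate subgroup has a Lie quasi-model.
\end{corollary}

\begin{proof}
Replace $H_0$ by the closure of the subgroup $f(\Gamma_0)A$. By the Gleason--Yamabe theorem, there are an open subgroup $H_1\subset H_0$ and a compact normal subgroup $N$ of $H_1$ such that $H=H_1/N$ is a connected Lie group. Since $A$ is connected, it lies in $H_1$. So $\Gamma=f^{-1}(H_1)$ is a subgroup, and $f(\Gamma)A$ is dense in $H_1$.

Let $D\subset H_0$ be compact. It meets finitely many cosets of $H_1$, so $f^{-1}(D)$ lies in finitely many cosets $x_j\Gamma$ with $x_j\in\Gamma_0$. By (1), each set $x_j^{-1}f^{-1}(D)\cap\Gamma$ has relatively compact image under $f$. The same argument applies to right cosets. Hence $f^{-1}(D_1)$ is commensurable with $\Lambda$ for every sufficiently large compact set $D_1\subset H_1$.

Finally, $N$ is compact and $N\cap A$ is trivial. So $A$ embeds as a closed normal subgroup of $H$, and the map $\Gamma\to H$ induced by $f$ satisfies the three conditions of Definition \ref{Definition: quasi-model}.
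\end{proof}

\end{document}
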